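\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,latexsym}

\newenvironment{rmk}{\begin{trivlist}\item[]{\bf Remark:} }{\end{trivlist}}
\newenvironment{ex}{\begin{trivlist}\item[]{\bf Example:} }{\end{trivlist}}
\newenvironment{prf}{\begin{trivlist}\item[]{\bf Proof:} }{\hfill $\Box$ \end{trivlist}}
\newtheorem{thm}{Theorem}
\newtheorem{prp}[thm]{Proposition}
\newtheorem{definition}{Definition}

\newcommand{\lie}[1]{\mathfrak{#1}}
\newcommand{\R}{\mathbf{R}}
\newcommand{\C}{\mathbf{C}}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\PP}{{\rm P}}
\newcommand{\cO}{{\mathcal O}}
\newcommand{\cE}{{\mathcal E}}
\newcommand{\cF}{{\mathcal F}}
\newcommand{\cG}{{\mathcal G}}
\newcommand{\cH}{{\mathcal H}}
\newcommand{\cL}{{\mathcal L}}
\newcommand{\cR}{{\mathcal R}}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\ad}{ad}

\begin{document}
\title{Harmonic tori and commuting pairs}
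\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\noindent{\bf Abstract:} A harmonic map from a 2-torus to a compact Lie group or symmetric space is shown to be of finite type exactly when the pull-back of the complexified tangent bundle is semistable. Every harmonic torus in $U(n)$, or in a Grassmannian of $\C^n$, is obtained from one of finite type by adding at most $n-1$ unitons. The tori of finite type in $U(n)$ are in turn classified by sheaves on compact curves in the twistor space of $T^2\times\R^2$. No assumption is made on the Higgs field or on the singularities of the spectral curve.

\section{Introduction}
A harmonic map from a surface to a compact Lie group is described by a family of flat connections, and on a sphere or a torus one hopes to solve the equations by algebraic geometry. For the sphere there is Uhlenbeck's theorem \cite{U}: every harmonic map to $U(n)$ comes from a constant by applying, at most $n-1$ times, a holomorphic operation called adding a uniton.

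For the torus, Hitchin \cite{H1} dealt with $SU(2)$ using a spectral curve. Burstall, Ferus, Pedit and Pinkall \cite{BFPP} studied, for any compact group, the maps of {\it finite type}, which are found by integrating commuting flows on a finite-dimensional space. They proved that a harmonic torus $\varphi$ is of this kind when $\varphi^{-1}\varphi_z$ is semisimple. Burstall \cite{B} accounted for all harmonic tori in spheres and complex projective spaces, McIntosh \cite{M2} gave spectral data for the non-isotropic ones in projective space, and there are results for some further targets in \cite{Ud},\cite{OU}. But Pacheco \cite{P} found tori in quaternionic projective space which are neither of finite type nor built from a constant by unitons. The general problem, to decide which harmonic tori are of finite type and to construct all the others, has as far as we know remained open.

Here we show that a harmonic torus in a compact group or symmetric space is of finite type if and only if the pulled-back tangent bundle is semistable (Theorems \ref{finite} and \ref{symm}). We prove that Uhlenbeck's theorem holds on the torus, with the same sharp bound $n-1$, once constant maps are replaced by maps of finite type (Theorem \ref{factor}), and we give spectral data for all tori of finite type in $U(n)$ (Theorem \ref{data}). The spectral curve turns out to have finite genus even for a noncompact target (Theorem \ref{curve}), which covers Willmore tori in any codimension.

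The idea comes from Hitchin's paper \cite{H2} on Nahm's equations. There a zero of a natural vector field on a moduli space is converted into a pair of commuting matrices depending on a point of $\PP^1$, and hence into a sheaf on the twistor space $\cO(1)\oplus\cO(1)$ of $\R^4$. Because one works with the sheaf and never with eigenvectors, the curve may be as singular as it likes. Our vector field is translation on the torus, acting on holomorphic bundles, and its zeros are the semistable bundles of degree zero. They again yield a commuting pair, and a sheaf on the same twistor space divided by a lattice. Functions on its support then provide the polynomial Killing fields which define finite type.

\section{Harmonic maps and $\lambda$-connections}
\subsection{Flat connections}
Let $M=\C/\Gamma$ be a torus with coordinate $z$ and $G\subseteq U(n)$ a compact connected group. Given $\varphi:M\rightarrow G$ put $A=\varphi^{-1}\varphi_z/2$. Then \cite{U} $\varphi$ is harmonic if and only if
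\begin{equation}
\nabla_\lambda=d+(1-\lambda^{-1})A\,dz-(1-\lambda)A^*d\bar z
\label{loop}
\end{equation}
is flat for all $\lambda\in\C^*$. We have $\nabla_1=d$ and $\nabla_{-1}=d+\varphi^{-1}d\varphi$. Their mean $D=d+A\,dz-A^*d\bar z$ gives each associated vector bundle a holomorphic structure of degree zero. In the adjoint representation $D$ is the pull-back of the Levi-Civita connection, and this is the holomorphic structure we put on $\varphi^*TG\otimes\C$.

For a matrix function of $\lambda$ write $X^\dagger(\lambda)=X(1/\bar\lambda)^*$. There is a simple way to recognize the form (\ref{loop}). Suppose $d+a\,dz+b\,d\bar z$ is holomorphic in $\lambda\in\C^*$, unitary for $|\lambda|=1$, equal to $d$ for $\lambda=1$, and that $\lambda a$ and $b$ are regular at $\lambda=0$. Then $a=-b^\dagger$ is regular at infinity, so by Liouville's theorem the connection is (\ref{loop}) for some $A$.

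\begin{definition} A polynomial Killing field is a Laurent polynomial $\xi=\sum_{|j|\le\ell}\xi_j\lambda^j$ with smooth coefficients $\xi_j:\C\rightarrow\lie{g}\otimes\C$, which takes values in $\lie{g}$ for $|\lambda|=1$ and satisfies $\nabla_\lambda\xi=0$. The map $\varphi$ is of finite type if, for some $\ell\ge1$, there is one with $\xi_{-\ell}=A$.
\end{definition}

This is the notion of \cite{BFPP},\cite{BP1}. One often asks that $\xi$ vanish at $\lambda=1$, or that $\xi_{-\ell}=cA$ for some other nonzero constant $c$. Multiplying by $(\lambda-\lambda^{-1})^2$ or by $c\lambda^{-2}+\bar c\lambda^2$ shows that this makes no difference.

We may also assume that $\xi$ is defined on $M$. Indeed, for fixed $\ell$ the Killing fields form a finite-dimensional real vector space, with a norm $\int_{|\lambda|=1}|\xi|^2$ which is independent of $z$. The lattice $\Gamma$ acts isometrically and preserves the affine subspace $\xi_{-\ell}=A$, so it fixes the point of that subspace nearest the origin.

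Some of what follows needs no reality condition. By a {\it loop} we shall mean any family of flat connections on $M\times\C^n$ of the form
\begin{equation}
\nabla_\lambda=d+(\lambda^{-1}B_0+B_1)dz+(C_0+\lambda C_1)d\bar z.
\label{general}
\end{equation}

\subsection{Bundles on the torus}\label{atiyah}
The characters of $M$ are $\chi_\eta=\exp(\eta\bar z-\bar\eta z)$, where $\eta$ lies in the dual lattice
$$\Gamma^\vee=\{\eta\in\C:\eta\bar\gamma-\bar\eta\gamma\in2\pi i\Z\ \mbox{ for all }\gamma\in\Gamma\}.$$
By Atiyah's classification \cite{A1} and Weil's theorem \cite{A2}, the following are equivalent for a holomorphic vector bundle $E$ on $M$:
\begin{itemize}
\item $E$ is semistable of degree zero,
\item $E$ has a holomorphic connection,
\item $E$ is isomorphic to $M\times\C^n$ with the operator $\partial_{\bar z}+V$, for a constant matrix $V$.
\end{itemize}
Multiplying the generalized eigenspaces of $V$ by characters, we can arrange that no two eigenvalues differ by a nonzero element of $\Gamma^\vee$. We then call $V$ {\it non-resonant}, an open condition. The operator $\partial_{\bar z}+\ad V$ acts on the Fourier mode $\chi_\eta$ as $\eta+\ad V$, so in this case it is invertible on matrix functions of mean zero.

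\subsection{Lattices and unitons}\label{lattices}
Following Deligne and Simpson \cite{S}, we study a loop near $\lambda=0$ as a {\it $\lambda$-connection}. For us this is a pair of commuting operators
$$\delta=\lambda\partial_z+B,\qquad\bar\delta=\partial_{\bar z}+C$$
where $B,C$ are smooth matrix functions on $M$, polynomial in $\lambda$. The local solutions of $\bar\delta s=0$ which are holomorphic in $\lambda$ form a holomorphic vector bundle $\cE$ on the surface $M\times\C$, and $\delta$ acts on its sections. On $E=\cE/\lambda\cE$ it induces an endomorphism $\Phi$, the Higgs field. For $\lambda\ne0$ the restriction $E_\lambda$ of $\cE$ has the holomorphic connection $\delta/\lambda$, so $E_\lambda$ is semistable and $\deg E=0$. For a harmonic map, $E$ is the holomorphic bundle defined by $D$ and $\Phi=-A$.

\begin{definition} A lattice is a locally free subsheaf $\cH\subseteq\cE$ which is preserved by $\delta$ and contains $\lambda^k\cE$ for some $k$. It is called semistable if the degree zero bundle $\cH/\lambda\cH$ is semistable.
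\end{definition}

Reflexive sheaves on a smooth surface are locally free. So if a coherent subsheaf of $\cE$ is preserved by $\delta$ and contains $\lambda^k\cE$, then its double dual, which differs from it at finitely many points, is a lattice.

Let $S\subseteq E$ be a $\Phi$-invariant holomorphic subbundle. The sections of $\cE$ whose value at $\lambda=0$ lies in $S$ form a lattice, the {\it modification} along $S$. If $\pi$ is the orthogonal projection onto $S$ and $\kappa=\pi+\lambda\pi^\perp$, then $\kappa^{-1}\delta\kappa$ and $\kappa^{-1}\bar\delta\kappa$ are again polynomial in $\lambda$, and $\kappa$ identifies the bundle of this new $\lambda$-connection with the lattice.

Any lattice $\cH\supseteq\lambda^k\cE$ is reached by $k$ modifications. To see this, put
\begin{equation}
\cE_j=\{s\in\cE:\lambda^{k-j}s\in\cH\},\qquad 0\le j\le k.
\label{chain}
\end{equation}
These sheaves are reflexive, hence lattices, with $\cE_0=\cE$, $\cE_k=\cH$ and $\lambda\cE_j\subseteq\cE_{j+1}\subseteq\cE_j$. By Hartogs' theorem $\cE_j/\cE_{j+1}$ is torsion-free on $M$. So $\cE_{j+1}/\lambda\cE_j$ is an invariant subbundle of $\cE_j/\lambda\cE_j$, and $\cE_{j+1}$ is the modification along it.

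For a harmonic map to $U(n)$, a subbundle $S$ as above is what Uhlenbeck calls a {\it uniton}. Since $\kappa$ is unitary on the unit circle and $\kappa(1)=1$, the loop $\kappa^{-1}\nabla_\lambda\kappa$ has the form (\ref{loop}). It belongs to the harmonic map $\varphi(\pi-\pi^\perp)$, which is said to be obtained by adding the uniton. The step can be reversed, for $S^\perp$ is a uniton of the new map: it corresponds to the lattice $\lambda\cE$ and leads back to $-\varphi$.

\begin{prp}\label{langton} Every $\lambda$-connection on $M$ has a semistable lattice.
\end{prp}
\begin{prf} Choose $\lambda_0\ne0$ and a line bundle $L$ of degree zero such that $E_{\lambda_0}\otimes L$ has no cohomology. Let $q:M\times\C\rightarrow\C$ be the projection. For any lattice $\cH$ we then have $q_*(\cH\otimes L)=0$, and $R^1q_*(\cH\otimes L)$ is a torsion sheaf. Let $c(\cH)$ be its length at $0$, and take $\cH$ with $c(\cH)$ minimal.

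If $\cH/\lambda\cH$ is unstable, its maximal destabilizing subbundle $S$ is preserved by every endomorphism, in particular by the Higgs field. The quotient $Q$ has negative degree. For the modification $\cH'$ along $S$, the sequence $0\rightarrow\cH'\rightarrow\cH\rightarrow Q\rightarrow0$ gives
$$c(\cH')=c(\cH)+\chi(Q\otimes L)=c(\cH)+\deg Q<c(\cH),$$
which is a contradiction.
\end{prf}

\begin{rmk} This is Langton's semistable reduction \cite{L}. For harmonic maps to $U(n)$, the removal of destabilizing unitons, with the energy in place of $c$, is due to Valli \cite{V}, see also \cite{OV}. On a sphere it ends with a constant map. What we have to find is where it ends on a torus, and how many steps are needed.
\end{rmk}

\section{The spectral sheaf}
\subsection{Commuting pairs}
Translating a bundle $E$ along $\partial/\partial z$ gives an infinitesimal deformation in $H^1(M,\End E)$, which is the obstruction to a holomorphic connection. The semistable bundles of degree zero are therefore the zeros of this vector field. As with the Nahm flow in \cite{H2}, a zero gives rise to a commuting pair.

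\begin{prp}\label{pair} Suppose $E$ is semistable. Then for $\lambda$ in a disc $\Delta$ about $0$ there is a gauge transformation $g(z,\lambda)$, smooth on $M\times\Delta$ and holomorphic in $\lambda$, such that $g(0,\lambda)=1$ and
$$g^{-1}\delta g=\lambda\partial_z+U(\lambda),\qquad g^{-1}\bar\delta g=\partial_{\bar z}+V(\lambda).$$
Here $U,V$ are commuting matrices, holomorphic in $\lambda$ and independent of $z$, and $V$ is non-resonant.
\end{prp}
\begin{prf} After a gauge transformation independent of $\lambda$ we may assume that $C(z,0)=V_0$ is constant and non-resonant. Let $X$ be a matrix function of mean zero in the Sobolev space $L^2_3$, let $V$ be a constant matrix, and put $g=1+X$. The map
$$(X,V)\mapsto gVg^{-1}-g_{\bar z}g^{-1}\in L^2_2$$
is holomorphic near $(0,V_0)$, and its derivative there is $(\dot X,\dot V)\mapsto\dot V-(\partial_{\bar z}+\ad V_0)\dot X$. By Section \ref{atiyah} this is an isomorphism. The inverse function theorem gives $g$ and $V$, holomorphic in $\lambda$ near $0$, with $g^{-1}\bar\delta g=\partial_{\bar z}+V$. Being a holomorphic isomorphism between two bundles on $M\times\Delta$, $g$ is smooth. We shrink $\Delta$ so that $V$ stays non-resonant.

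Now write $g^{-1}\delta g=\lambda\partial_z+U$. Since $\delta$ commutes with $\bar\delta$ we have $U_{\bar z}+[V,U]=0$. Non-resonance kills every Fourier coefficient of $U$ except the constant one, and then $[V,U]=0$. Finally we replace $g$ by $g(z,\lambda)g(0,\lambda)^{-1}$, which conjugates $U$ and $V$.
\end{prf}

For a loop, let $\Psi(z,\lambda)$ be the parallel frame on $\C$ with $\Psi(0,\lambda)=1$. The holonomy matrices $H_\gamma(\lambda)=\Psi(\gamma,\lambda)$ commute and are holomorphic on $\C^*$, and $\Psi(z+\gamma)=\Psi(z)H_\gamma$. In the situation of the proposition we have, for small $\lambda\ne0$,
\begin{equation}
\Psi=gP,\qquad P=\exp(-z\lambda^{-1}U-\bar zV),\qquad H_\gamma=\exp(-\gamma\lambda^{-1}U-\bar\gamma V).
\label{hol}
\end{equation}

\subsection{The twistor space}\label{twistor}
On the total space of $\cO(1)\oplus\cO(1)\rightarrow\PP^1$ take fibre coordinates $(u,v)$ over $\lambda\ne\infty$ and $(\tilde u,\tilde v)=(u/\lambda,v/\lambda)$ over $\lambda\ne0$. The dual lattice acts freely and properly by
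$$(\lambda,u,v)\mapsto(\lambda,u-\lambda\bar\eta,v+\eta).$$
This action is induced by translations of $\R^4$, and for real $\eta$ it is given by the formula used in \cite{H2}. The quotient $p:Z\rightarrow\PP^1$ is the twistor space of $T^2\times\R^2$. The functions
$$h_\gamma=\exp(-\gamma\lambda^{-1}u-\bar\gamma v)=\exp(-\gamma\tilde u-\bar\gamma\lambda\tilde v)$$
identify $p^{-1}(\C^*)$ with $\C^*\times\Hom(\Gamma,\C^*)$. The joint eigenvalues of the holonomy of a loop thus form an analytic curve in $p^{-1}(\C^*)$, and we call its closure $\Sigma\subset Z$ the {\it spectral curve}.

\begin{thm}\label{curve} The spectral curve of any loop (\ref{general}) is a compact analytic curve, finite over $\PP^1$. In particular it is projective, and its normalization has finite genus.
\end{thm}
\begin{prf} A modification conjugates the holonomy for $\lambda\ne0$. So by Proposition \ref{langton}, to study $\Sigma$ near $\lambda=0$ we may suppose that $E$ is semistable. The joint spectrum of $U,V$ is a curve in $\Delta\times\C^2$, finite over $\Delta$, and by (\ref{hol}) its image in $Z$ is $\Sigma\cap p^{-1}(\Delta)$. Exchanging $z$ with $\bar z$ and $\lambda$ with $\lambda^{-1}$ gives the same conclusion at infinity.
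\end{prf}

\begin{rmk} The conformal Gauss map of a Willmore surface in $S^m$ is a harmonic map to a pseudo-Riemannian symmetric space of $SO(m+1,1)$ \cite{E}, and so defines a loop. The spectral curve of a Willmore torus therefore has finite genus for all $m$. For $m=3$ and $m=4$, finiteness was proved by Schmidt \cite{Sch} and Bohle \cite{Bo}.
\end{rmk}

Suppose now that the bundles at $\lambda=0$ and $\lambda=\infty$ are both semistable. For a harmonic map the second is the conjugate of the dual of the first, so this is a single condition. Two commuting holomorphic matrices on an open set $\Omega\subset\PP^1$ express $\cO_\Omega^n$ as the direct image of a coherent sheaf on $\Omega\times\C^2$, supported on their joint spectrum. Apply this to the holonomy over $\C^*$, to $(U,V)$ over $\Delta$, and to the corresponding pair at infinity, and push the last two sheaves down to $Z$. By (\ref{hol}) they patch together to give the {\it spectral sheaf} $\cF$ on $Z$, with an isomorphism $p_*\cF\cong\cO^n$. We give its support $\Sigma$ the structure defined by the annihilator, so that
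$$\cR=p_*\cO_\Sigma\subseteq\End(\cO^n)$$
is a locally free sheaf of commutative algebras on $\PP^1$.

Because $V$ is non-resonant, the joint spectrum of $U,V$ meets each orbit of $\Gamma^\vee$ at most once. It therefore maps isomorphically to $\Sigma\cap p^{-1}(\Delta)$, and so over $\Delta$ the algebra $\cR$ is generated by $U$ and $V$. The same holds at infinity.

\begin{ex} If the coefficients in (\ref{general}) are constant, flatness says that $B_0+\lambda B_1$ commutes with $C_0+\lambda C_1$. These are the pairs which describe fixed points of the Nahm flow in \cite{H2}, and $\Sigma$ is the image in $Z$ of the space curve constructed there. For a general loop such a pair need only exist locally in $\lambda$.
\end{ex}

\section{Tori of finite type}
\subsection{Lie groups}
\begin{thm}\label{finite} Let $G$ be a compact connected Lie group. A harmonic map $\varphi:M\rightarrow G$ is of finite type if and only if $\varphi^*TG\otimes\C$ is semistable. For $G=U(n)$ this is equivalent to the semistability of $E$.
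\end{thm}
\begin{prf} Let $\xi$ be a polynomial Killing field on $M$ with $\xi_{-\ell}=A$. In any representation of $G$ the operator
$$\delta+\lambda^\ell\xi=\lambda(\partial_z+A+\xi_{1-\ell})+O(\lambda^2)$$
commutes with $\bar\delta$. Dividing by $\lambda$ and setting $\lambda=0$ we obtain a holomorphic connection. Hence every associated bundle is semistable.

Conversely, let $\rho$ be the adjoint representation, or the standard one if $G=U(n)$, and suppose that the associated bundle is semistable. Apply Section \ref{twistor} to the loop in this representation. A local section $f$ of $\cR$ commutes with the holonomy, so $\hat f=\Psi f\Psi^{-1}$ is a parallel endomorphism defined on $M$. Over $\Delta$ it commutes with $U$ and $V$, so $\hat f=gfg^{-1}$ by (\ref{hol}). Thus $\hat f$ is regular at $\lambda=0$ if $f$ is, and likewise at infinity. Moreover the value of $\hat U$ at $\lambda=0$ is the Higgs field $-\rho(A)$.

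For all large $\ell$ we have $H^1(\PP^1,\cR(\ell-1))=0$. There is then a section $f$ of $\cR$ on $\PP^1\backslash\{0\}$ such that $\lambda^\ell f$ is regular at $0$ and agrees there with $-U$. It follows that $\hat f$ is a polynomial in $\lambda^{-1}$ of degree at most $\ell$, in which the coefficient of $\lambda^{-\ell}$ is $\rho(A)$.

Orthogonal projection onto $\rho(\lie{g}\otimes\C)$ is $G$-equivariant, so it commutes with $\nabla_\lambda$. Apply it to $\hat f$, and identify $\rho(\lie{g})$ with the ideal orthogonal to the kernel of $\rho$. This kernel is central. By the flatness of (\ref{loop}) the component $A_0$ of $A$ in it is holomorphic, hence constant. Adding $\lambda^{-\ell}A_0$ we get a parallel, $\lie{g}\otimes\C$-valued polynomial $\zeta$ in $\lambda^{-1}$ whose top coefficient is $A$. Then $\xi=\zeta-\zeta^\dagger$ is a polynomial Killing field with $\xi_{-\ell}=A$.
\end{prf}

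\begin{rmk} Since semistability is an open condition, any harmonic torus sufficiently close in the smooth topology to one of finite type is again of finite type.
\end{rmk}

\subsection{Symmetric spaces}
Let $N$ be a compact Riemannian symmetric space and $G$ its group of transvections. For a harmonic map $\psi:M\rightarrow N$, let $s(z)$ be the geodesic symmetry at $\psi(z)$. The Cartan immersion is totally geodesic, so $\varphi=s(0)s$ is a harmonic map to $G$. It satisfies $sAs=-A$ and $s\nabla_\lambda s=\nabla_{-\lambda}$. One says \cite{BP1} that $\psi$ is of finite type if there is a polynomial Killing field with $\xi_{-\ell}=A$, with $\ell$ odd, and with $s\xi(\lambda)s=\xi(-\lambda)$.

\begin{thm}\label{symm} A harmonic map $\psi:M\rightarrow N$ is of finite type if and only if $\psi^*TN\otimes\C$, with the holomorphic structure given by the Levi-Civita connection, is semistable.
\end{thm}
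\begin{prf} If $\varphi$ is of finite type, the previous proof gives a Killing field for every large $\ell$. We take $\ell$ odd and average $\xi(\lambda)$ with $s\xi(-\lambda)s$, which leaves $\xi_{-\ell}$ unchanged. So $\psi$ is of finite type if and only if $\varphi$ is.

The eigenspaces of $s$ give a $D$-parallel splitting $M\times\lie{g}=\lie{k}_\psi\oplus\lie{p}_\psi$, where $\lie{p}_\psi$ is $\psi^*TN$ with its Levi-Civita connection. Since $\lie{k}_\psi=[\lie{p}_\psi,\lie{p}_\psi]$, the bundle $\lie{k}_\psi$ is isomorphic to a parallel direct summand of $\Lambda^2\lie{p}_\psi$. Having a holomorphic connection is inherited by exterior powers and direct summands. Hence $\varphi^*TG\otimes\C$ has one if and only if $\lie{p}_\psi\otimes\C$ does, and Theorem \ref{finite} applies.
\end{prf}

\begin{ex} For $N=S^2$ the bundle is $L\oplus L^*$ with $\deg L=2\deg\psi$. We recover the fact that the harmonic tori of finite type in $S^2$ are those of degree zero.
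\end{ex}

\subsection{Spectral data}
A torus of finite type can be rebuilt from its spectral sheaf. The reconstruction uses a familiar positivity argument, which in the language of loop groups is McIntosh's Iwasawa decomposition \cite{M1}, applied to harmonic maps in \cite{BP2}. What Proposition \ref{pair} adds is that every torus of finite type arises this way.

\begin{thm}\label{data} The spectral sheaf gives a bijection between harmonic maps $\varphi:M\rightarrow U(n)$ of finite type with $\varphi(0)=1$, and isomorphism classes of the following data:
\begin{itemize}
\item a coherent sheaf $\cF$ on $Z$ whose support is compact and finite over $\PP^1$,
\item an isomorphism $p_*\cF\cong\cO^n$ such that the matrices $H_\gamma(\lambda)$ by which the functions $h_\gamma$ act are unitary for $|\lambda|=1$ and equal to $1$ for $\lambda=\pm1$.
\end{itemize}
\end{thm}
\begin{prf} A map of finite type has such data by Theorem \ref{finite} and Section \ref{twistor}. Note that the data are determined by the matrices $H_\gamma$: the support is the closure of their joint spectrum, and the matrix by which a local function acts is determined by its values for $\lambda\in\C^*$.

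Given the data, lift the finitely many points of the support over $\lambda=0$ to $\cO(1)\oplus\cO(1)$. The coordinates $u,v$ then act near $\lambda=0$ by commuting holomorphic matrices $U,V$. Define $P$ as in (\ref{hol}), so that $P(z+\gamma)=P(z)H_\gamma$. For $z\in\C$ let $W_z$ be the vector bundle on $\PP^1$ which is $\cO^n$ over $\C^*$, and for which $f$ is regular at $0$ if $Pf$ is, and at $\infty$ if $(P^\dagger)^{-1}f$ is. Another choice of lifts multiplies $P$ on the left by $\sum\chi_{\eta_j}(z)\Pi_j(\lambda)$, where the $\Pi_j$ are complementary idempotents holomorphic at $0$. This does not change $W_z$.

Since $W_0$ is trivial, $\deg W_z=0$. If $f_1,f_2$ are global sections then
$$f_1^\dagger f_2=((P^\dagger)^{-1}f_1)^\dagger(Pf_2)$$
is regular at $0$, and similarly at $\infty$, so it is constant. A section which vanishes at $\lambda=1$ therefore vanishes on the whole unit circle. Hence $W_z(-1)$ has no sections and $W_z$ is trivial. Let the columns of $\Psi(z,\lambda)^{-1}$ be the sections which give the standard basis at $\lambda=1$. Then $\Psi$ is unitary for $|\lambda|=1$ and $\Psi(0,\lambda)=1$. It is real analytic in $z$, because $W_z$ depends holomorphically on $z$ and $\bar z$ regarded as independent variables. Multiplication by $H_\gamma$ maps $W_{z+\gamma}$ to $W_z$ and $H_\gamma(1)=1$, so $\Psi(z+\gamma)=\Psi(z)H_\gamma$.

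It follows that $\nabla_\lambda=d-d\Psi\,\Psi^{-1}$ and $g=\Psi P^{-1}$ are defined on $M$. By construction $g$ is holomorphic and invertible at $\lambda=0$, and
$$g^{-1}\nabla_\lambda g=d+\lambda^{-1}U\,dz+V\,d\bar z.$$
So $\nabla_\lambda$ has the form (\ref{loop}), and $E$ is semistable by Section \ref{atiyah}. Since $H_\gamma(-1)=1$, the map $\varphi=\Psi(z,-1)^{-1}$ is defined on $M$. It is harmonic, of finite type, and has the given holonomy.

This proves surjectivity. If we start from a map of finite type, then (\ref{hol}) and unitarity show that the columns of the inverse of its parallel frame are sections of $W_z$. They give the standard basis at $\lambda=1$, so the construction returns the original map.
\end{prf}

\begin{rmk} Commuting unitary matrices are diagonalizable, so here $\cR$ has no nilpotents and $\Sigma$ is reduced. But $\cF$ is only required to be torsion-free, and not to have rank one. Of the two kinds of sheaf with a repeated characteristic polynomial discussed in \cite{H2}, the reality condition allows bundles of higher rank on the reduced curve and excludes generalized line bundles on a ribbon. The usual transcendental period conditions are contained in the requirement that the curve lie in $Z$.
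\end{rmk}

\section{Factorization}
\subsection{Diagonal Higgs fields}
Proposition \ref{langton} and Theorem \ref{finite} already show that finitely many unitons reduce any harmonic torus in $U(n)$ to finite type. To bound their number in terms of $n$ alone we need a local test for semistability, valid on a ramified cover of the $\lambda$-line.

\begin{prp}\label{diag} Let $\lambda=\mu^m$, and let $\cG$ be a locally free $\cO_M[[\mu]]$-module of finite rank with an operator satisfying $\delta(fs)=\lambda f_zs+f\delta s$. Suppose that near some point of $M$ there is a frame $b_i$ with
$$\delta b_i\equiv u_ib_i\pmod\lambda,\qquad u_i\in\C[[\mu]].$$
Then $\cG/\mu\cG$ has a holomorphic connection.
\end{prp}
\begin{prf} We use induction on the rank. Let $a\le m$ be the largest integer such that all the $u_i$ are congruent modulo $\mu^a$. On $\cG/\mu^a\cG$ the operator $\delta-u_1$ is $\cO_M$-linear and vanishes on an open set, so it vanishes everywhere. Thus $\delta_1=\mu^{-a}(\delta-u_1)$ acts on $\cG$. If $a=m$, as is the case in rank one, it induces the required connection.

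Otherwise $\delta_1$ is linear modulo $\mu^{m-a}$, and induces an endomorphism $\Phi_1$ of $\cG/\mu\cG$ whose eigenvalues are constant and not all equal. The decomposition into generalized eigenspaces lifts uniquely to a $\delta_1$-invariant decomposition of $\cG$. This is the classical splitting lemma \cite{W}: in a local frame, off-diagonal blocks of order $\mu^k$ are removed by a gauge transformation $1+\mu^kX$ with $X$ off-diagonal. Here $X$ exists and is unique because $\ad\Phi_1$ is invertible on these blocks, while $X_z$ enters only at order $\mu^{k+m-a}$. By uniqueness the local decompositions agree.

Modulo $\mu^{m-a}$ the operator $\delta_1$ is diagonal in the frame $b_i$. So the summands have frames $b_i'\equiv b_i$ modulo $\mu^{m-a}$, and
$$\delta_1b_i'\equiv\mu^{-a}(u_i-u_1)b_i'\pmod{\mu^{m-a}}.$$
Multiplying by $\mu^a$, we see that each summand satisfies the hypothesis. Each has smaller rank, so the result follows.
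\end{prf}

\begin{rmk} For $m=1$ this says that $E$ is semistable whenever $\Phi$ is semisimple. So Theorem \ref{finite} contains the finite type theorem of \cite{BFPP}.
\end{rmk}

\subsection{Counting unitons}
We identify the Grassmannians of $\C^n$ with the components of $\{\varphi\in U(n):\varphi^2=1\}$.

\begin{thm}\label{factor} Every harmonic map $\varphi:M\rightarrow U(n)$ can be written as
$$\varphi=\varphi_0(\pi_1-\pi_1^\perp)\cdots(\pi_r-\pi_r^\perp),\qquad r\le n-1,$$
where $\varphi_0:M\rightarrow U(n)$ is harmonic of finite type and each $\pi_j$ is the projection onto a uniton of the preceding partial product. If $\varphi$ maps to a Grassmannian, then the factors can be chosen so that $\varphi_0$ and all the partial products map to Grassmannians.
\end{thm}
\begin{prf} The main point is to find a semistable lattice containing $\lambda^{n-1}\cE$. Start with any semistable lattice $\cH_0\supseteq\lambda^k\cE$, and its commuting pair $U,V$. The field of convergent Puiseux series is algebraically closed, so after a substitution $\lambda=\mu^m$ the two matrices preserve a full flag, which extends holomorphically over $\mu=0$. Let $u_i(\mu),v_i(\mu)$ be their eigenvalues on its successive quotients. We denote pull-back to the $\mu$-disc by a tilde. Then $\tilde\cH_0$ has a flag of $\delta$-invariant subbundles, whose quotients are the line bundles $\cL_i$ with operators $\lambda\partial_z+u_i$ and $\partial_{\bar z}+v_i$. Locally $\cL_i$ is generated by $\exp(-v_i\bar z)$, on which $\delta$ acts as multiplication by $u_i$.

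The inclusion $\tilde\cE\subseteq\lambda^{-k}\tilde\cH_0$ induces a $\delta$-invariant filtration $\tilde\cE^1\subset\dots\subset\tilde\cE^n=\tilde\cE$. Away from finitely many points of $M\times\{0\}$, its $i$-th quotient is $\cL_i$ multiplied by a power of $\mu$. So near a general point $\tilde\cE$ has a frame adapted to the filtration with
$$\delta b_i=u_ib_i+\sum_{j<i}c_{ji}b_j.$$
Let $\cG$ be the double dual of $\tilde\cE^1+\lambda\tilde\cE^2+\dots+\lambda^{n-1}\tilde\cE^n$. It is preserved by $\delta$, and $\lambda^{n-1}\tilde\cE\subseteq\cG\subseteq\tilde\cE$. Near the same point it has the frame $b_i'=\lambda^{i-1}b_i$, and
$$\delta b_i'=u_ib_i'+\sum_{j<i}\lambda^{i-j}c_{ji}b_j'\equiv u_ib_i'\pmod\lambda.$$
By Proposition \ref{diag}, applied to the formal completion, $\cG/\mu\cG$ is semistable of degree zero. So is the bundle $\cG/\lambda\cG$ on $M$, which is an iterated extension of copies of it.

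To return to the variable $\lambda$, write $\tilde\cE=\cE\oplus\mu\cE\oplus\dots\oplus\mu^{m-1}\cE$. Projection onto the first summand commutes with $\delta$. The double dual $\cH$ of the image of $\cG$ is therefore a lattice, and it contains $\lambda^{n-1}\cE$. The map $\cG/\lambda\cG\rightarrow\cH/\lambda\cH$ is generically surjective, so every quotient bundle of $\cH/\lambda\cH$ has non-negative degree. Since $\cH/\lambda\cH$ has degree zero, $\cH$ is semistable.

By Section \ref{lattices}, the chain (\ref{chain}) from $\cE$ to $\cH$ amounts to adding $n-1$ unitons to $\varphi$, some of which may be trivial. By Theorem \ref{finite} the result is of finite type. Reversing the steps, and absorbing a sign into $\varphi_0$, gives the factorization.

Suppose finally that $\varphi^2=1$. Then $\varphi\nabla_\lambda\varphi=\nabla_{-\lambda}$, so $(\sigma s)(z,\lambda)=\varphi(z)s(z,-\lambda)$ defines an involution of $\cE$ which anticommutes with $\delta$. Replace $\cH$ by the double dual of $\cH+\sigma\cH$. This is again semistable, since its restriction to $\lambda=0$ is generically generated by two semistable bundles of degree zero. Now the chain (\ref{chain}) is $\sigma$-invariant. The first projection $\pi$ therefore commutes with $\varphi$, and $\varphi(\pi-\pi^\perp)$ has square $1$. In the new gauge $\sigma$ is given by $\kappa(\lambda)^{-1}\varphi\kappa(-\lambda)=\varphi(\pi-\pi^\perp)$, so the argument repeats at each step.
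\end{prf}

\begin{ex} The bound cannot be improved. Take a holomorphic curve $M\rightarrow\PP^{n-1}$ lying in no hyperplane, with local lift $f$ and osculating flag $F_1\subset\dots\subset F_n$. For the constant map, where $\delta=\lambda\partial_z$, the sheaf
$$\cE=F_1+\lambda F_2+\dots+\lambda^{n-1}F_n$$
is a lattice, and so is the bundle of a harmonic map $\varphi$ with trivial holonomy. If $\varphi$ comes from a map of finite type by adding $r$ unitons, there is a semistable lattice with $\lambda^r\cE\subseteq\cH\subseteq\cE$. For its commuting pair, $H_\gamma=1$ and non-resonance force $V=\eta$ and $U=-\lambda\bar\eta$ for some $\eta\in\Gamma^\vee$. Hence $\delta/\lambda=\partial_z$ preserves $\cH$. Since $\lambda^rf\in\cH$ we get $\lambda^rf^{(n-1)}\in\cE$, and so $r\ge n-1$.
\end{ex}

Any compact group or symmetric space has a totally geodesic immersion in some $U(n)$, so Theorem \ref{factor} applies to its harmonic tori as well. In that generality we make no claim that the partial products remain in the smaller space. Theorems \ref{data} and \ref{factor} together express every such torus by two pieces of algebraic geometry: a sheaf on a compact curve in $Z$, which carries all the holonomy, and a sequence of at most $n-1$ holomorphic subbundles on the torus itself.

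\end{document}
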